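\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mmop}{{M\bar\otimes M^\circ}}
\newcommand{\Der}{\mathsf{Der}_{1\otimes 1}}
\newcommand{\ang}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{\textbf{Free Stein Dimension and Free Independence}}
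\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a tracial von Neumann algebra $M$ contains a tuple of positive free Stein dimension over a diffuse subalgebra $B$ if and only if, for some non-zero projection $z\in B'\cap M$, there is a Haar unitary in $zMz$ free from $Bz$. Consequently $L(\F_2)$ embeds into every factor generated by at least two variables with finite free Fisher information. It also embeds into $L(G)$ whenever $\beta_1^{(2)}(G)\geq 1$, or $G$ is residually finite with $\beta_1^{(2)}(G)>0$. The free element is obtained by normalizing an operator one column at a time. The same construction proves Popa's weak free complementation conjecture: every amenable subalgebra of a free group factor is free from some Haar unitary in that factor.
\end{abstract}

\maketitle

\section*{Introduction.}

The regularity conditions of free probability measure how much a tuple resembles a free family. One of the weakest comes from the free Stein dimension $\sigma(X\colon B)$ of Charlesworth and Nelson \cite{CN21}. This is positive precisely when $B\ang{X}$ has a non-zero derivation into the coarse bimodule which vanishes on $B$ and has a conjugate variable in $L^2$. Such conditions have mostly been used to rule out structure, for instance property $\Gamma$ or $L^2$-rigidity \cite{Dab10,Pet09,CN22}. It is natural to ask whether they force the algebra to contain elements that really are free. This is part of von Neumann's problem for $\mathrm{II}_1$ factors, which asks whether every non-amenable $\mathrm{II}_1$ factor contains $L(\F_2)$. The closest results we know of are the following.
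\begin{itemize}
\item If $B\subset M$ is an irreducible inclusion of separable $\mathrm{II}_1$ factors, the ultrapower $B^\omega$ contains a Haar unitary free from $M$ \cite{Pop95}. So approximate freeness is present even in the hyperfinite factor, and the difficulty lies in making it exact.
\item If the conjugate variables of $X$ come from a small analytic perturbation of the quadratic potential, then $W^*(X)$ is a free group factor \cite{GS14}.
\item The free group factors are all isomorphic \cite{OAI26}. More generally, an algebra absorbs a free semicircular element if it has suitable derivations whose values and conjugate variables are polynomials \cite{Shl26}. Polynomiality is what allows these derivations to be exponentiated.
\item A torsion-free group with $\beta_1^{(2)}>0$ that satisfies a weak form of the Atiyah conjecture contains $\F_2$ \cite{PT11}. There are, however, torsion groups with $\beta_1^{(2)}>0$, even residually finite ones \cite{Osi09,LO11}.
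\item If $G$ is non-amenable, then $L(\mathbb{Z}\wr G)$ contains $L(\F_2)$ \cite{GL09}.
\end{itemize}

Our main result is that, over a diffuse subalgebra, free Stein dimension detects freeness exactly. No smallness, smoothness or Connes embeddability is assumed. All von Neumann algebras below have separable predual, and all groups are countable.

\begin{thmx}\label{thm:A}
Let $B$ be a diffuse von Neumann subalgebra of a tracial von Neumann algebra $(M,\tau)$. The following are equivalent.
\begin{enumerate}
\item $\sigma(X\colon B)>0$ for some finite tuple $X$ in $M$.
\item For some non-zero projection $z\in B'\cap M$, there is a Haar unitary in $zMz$ which is free from $Bz$.
\end{enumerate}
In particular, an irreducible subfactor $B\subset M$ satisfies \textup{(1)} if and only if its inclusion extends to a trace-preserving embedding $B*L(\F_\infty)\subset M$.
\end{thmx}

\begin{corx}\label{cor:B}
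A $\mathrm{II}_1$ factor contains $L(\F_2)$ if and only if it contains a tuple of positive free Stein dimension over a diffuse subalgebra. The following algebras contain $L(\F_2)$, and do so unitally when they are factors:
\begin{enumerate}
\item $W^*(x_1,\ldots,x_n)$, if $n\geq 2$ and $\Phi^*(x_1,\ldots,x_n)<\infty$;
\item $L(G)$, if $G$ has an infinite subgroup $H$ with $\beta_1^{(2)}(H)<\beta_1^{(2)}(G)$;
\item $L(G)$, if $\beta_1^{(2)}(G)\geq 1$, or if $G$ is residually finite and $\beta_1^{(2)}(G)>0$.
\end{enumerate}
\end{corx}

Popa has asked whether the maximal amenable subalgebras of a free group factor are freely complemented. His \emph{weak free complementation conjecture} asserts that each of them is at least free from some Haar unitary in the factor \cite{Pop24}. This was verified for the known examples of maximal amenable masas in \cite{BDH26}; see \cite{Shl26} for further freely complemented subalgebras. We prove the conjecture in a stronger form, phrased with Hayes' $1$-bounded entropy in the presence \cite{Hay18}.

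\begin{thmx}\label{thm:C}
Let $M=L(\F_n)$ with $2\leq n\leq\infty$, and let $B\subset M$ be a von Neumann subalgebra which is amenable or, more generally, satisfies $h(B\colon M)<\infty$. Then $M$ contains a Haar unitary free from $B$.
\end{thmx}

We prove this for $n=\infty$. The case of finite $n$ then follows from the isomorphism of \cite{OAI26,Shl26}, which is used nowhere else.

Both theorems rest on one construction. Regard an operator $y$ as a matrix with a continuum of columns, and reveal the columns in order. If the next column cannot be confined to a small subspace using the earlier ones, then it can be normalized so that its vector state on the past is the trace. The normalized columns sum to a free Poisson process. This is an analogue of the innovations process of filtering theory \cite{Kai68}, and the conclusion is in the spirit of Sinai's factor theorem and Seward's extension of it \cite{Sew20}. The remaining work is to find a suitable $y$. For Theorem~\ref{thm:A} we use an iteration in the style of Nash \cite{Nas54}, in which rough errors are absorbed by random Schur multipliers. For Theorem~\ref{thm:C} we use the entropy of random matrices.

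Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:poisson} constructs the free Poisson process. Section~\ref{sec:straight} carries out the iteration. Section~\ref{sec:main} proves Theorem~\ref{thm:A} and Corollary~\ref{cor:B}. Section~\ref{sec:wfc} proves Theorem~\ref{thm:C} and records what remains open.

\section{Preliminaries.}\label{sec:prelim}

\subsection{Notation.}
We write $\Tr$ for the tracial state $\tau\otimes\tau^\circ$ on $\mmop$, and omit the symbol $\circ$ on elements. Thus $(a\otimes b)(c\otimes d)=ac\otimes db$, and we set $(a\otimes b)\#x=axb$. The coarse bimodule is $L^2(\mmop)$ with $a\cdot\zeta\cdot b=(a\otimes b)\zeta$. The formula $(a\otimes b)^\dagger=b^*\otimes a^*$ defines a conjugate-linear $*$-automorphism of $\mmop$. Inner products are linear in the first variable, and freeness in a corner refers to the normalized trace.

\subsection{Derivations.}
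Let $B\subset\cM\subset M$ be unital $*$-algebras with $\cM$ weakly dense. Following \cite{CN21}, let $\Der(B\subset\cM)$ be the space of derivations $d\colon\cM\to L^2(\mmop)$ which vanish on $B$ and have a \emph{conjugate variable} $\xi_d\in L^2(M)$:
\[
\Tr(d(x))=\ang{x,\xi_d}\qquad (x\in\cM).
\]
We need two facts about free Stein dimension. First, $\sigma(X\colon B)=\sigma(X\colon W^*(B))$. Second, if $M=W^*(B,X)$, then $\sigma(X\colon B)>0$ if and only if $\Der(B\subset B\ang X)\neq 0$. See \cite[Proposition 2.4 and Lemma 3.1]{CN21}.

For $b\in\mmop$, let $db$ be the derivation $x\mapsto d(x)b$. If $b=\sum_j u_j\otimes v_j$ lies in the algebraic tensor product $\cM\otimes\cM^\circ$, expanding $\Tr(d(u_jxv_j))$ by the Leibniz rule as in \cite{Voi98} shows that $db\in\Der(B\subset\cM)$ and
\begin{equation}\label{eq:adjoint}
\|\xi_{db}-b^*\#\xi_d\|_2\leq\sum_j\Big(\|v_j\|\,\|(\tau\otimes1)d(u_j)\|_2+\|u_j\|\,\|(1\otimes\tau)d(v_j)\|_2\Big).
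\end{equation}
In particular $d$ is closable. The derivation $d^\dagger(x):=d(x^*)^\dagger$ has conjugate variable $\xi_d^*$. We call $d$ \emph{real} if $d=d^\dagger$, so that every $d$ is a linear combination of two real derivations.

\begin{prop}[\cite{DL92}; see also \cite{Pet09}]\label{prop:DL}
Let $\delta$ be a real closable derivation from $\cM$ into a finite multiple of the coarse bimodule. Then $\dom(\bar\delta)\cap M$ is a $*$-algebra on which $\bar\delta$ is a derivation, and $\exp(-t\delta^*\bar\delta)$ is a semigroup of trace-preserving unital completely positive maps. In particular $\ker\bar\delta=L^2(Q)$ for a von Neumann subalgebra $Q\subset M$.
\end{prop}

\subsection{Maximal abelian subalgebras.}\label{sec:masa}
Let $A\subset M$ be a diffuse masa, identified with $L^\infty[0,1]$ so that $\tau$ is Lebesgue measure. Write $e_I$ for the indicator of $I$, and $e_t:=e_{[0,t]}$. For $n$ a power of two, let $I_k=(\frac{k-1}{n},\frac kn]$. The maps $E_n(x)=\sum_k e_{I_k}xe_{I_k}$ are conditional expectations onto algebras decreasing to $A$. Hence $E_n(x)\to E_A(x)$ in $L^1$ for $x\in L^1(M)$, and strongly for $x\in M$.

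Put $\cA=A\bar\otimes A^\circ=L^\infty([0,1]^2)$ and $p_{kl}=e_{I_k}\otimes e_{I_l}$. In the same way, $\sum_{k,l}p_{kl}\zeta p_{kl}\to E_\cA(\zeta)$ in $L^2$ for $\zeta\in L^2(\mmop)$, and strongly for bounded $\zeta$. We call $c\in\cA$ \emph{symmetric} if $c=c^\dagger$, that is, $c(s,t)=\overline{c(t,s)}$.

Let $L^2_{ac}$ be the largest $A$-subbimodule of $L^2(M)$ on which $\#$ extends to a normal action of $\cA$. If $d$ is closable and vanishes on $A$, the polar decomposition of $\bar d$ embeds $(\ker\bar d)^\perp$ into the coarse bimodule, so $(\ker\bar d)^\perp\subset L^2_{ac}$. In particular, if $A\subset B$ and $d\in\Der(B\subset\cM)$, then $\xi_d\in L^2_{ac}$. By \eqref{eq:adjoint} and Kaplansky density,
\begin{equation}\label{eq:Amodule}
dc\in\Der(B\subset\cM)\quad\text{and}\quad\xi_{dc}=c^*\#\xi_d\qquad(c\in\cA).
\end{equation}

\section{Free Poisson Elements from Filtrations.}\label{sec:poisson}

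Fix a diffuse masa $A\subset M$ and an increasing family $(P_t)_{0\leq t\leq1}$ of von Neumann subalgebras of $M$. We do not assume that $A\subset P_t$.

\begin{defi}
The \textbf{predictable algebra} is the $*$-algebra
\[
\cP=\operatorname{span}\{b\otimes e_{(s,t]}\colon 0\leq s<t\leq1,\ b\in P_s\}\subset\mmop .
\]
It is represented on $L^2(M)$ by $\#$, and $\cP''$ denotes its weak closure in $\mmop$. A vector $y\in L^2(M)$ is \textbf{adapted} if $ye_ty^*\in L^1(P_t)$ for all $t$. It is \textbf{unpredictable on} a projection $q\in\cP''$ if, for positive contractions $g_k\in\cP$,
\[
\|g_k\#y\|_2\to0\quad\Longrightarrow\quad\Tr(g_kq)\to0.
\]
\end{defi}

The first lemma normalizes the columns of $y$.

\begin{lem}\label{lem:normalize}
Let $y$ be adapted and unpredictable on $q$, and let $q'\precsim q$ in $\cP''$. Then there is an adapted $W\in L^2(M)$ with $\ang{g\#W,W}=\Tr(gq')$ for all $g\in\cP$.
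\end{lem}
\begin{proof}
Let $\mathcal R$ be the von Neumann algebra generated by $\cP$ on $\overline{\cP\#y}\oplus L^2(\cP'')$. Let $\phi$ and $\psi$ be the vector functionals of $y$ and $q$, with supports $s(\phi),s(\psi)\in\mathcal R$. Approximate $1-s(\phi)$ strongly by positive contractions in $\cP$. Unpredictability gives $\psi(1-s(\phi))=0$, so $s(\psi)\leq s(\phi)$. As left modules, therefore,
\[
L^2(\cP'')q\cong L^2(\mathcal R)s(\psi)\subset L^2(\mathcal R)s(\phi)\cong\overline{\cP\#y}.
\]
Let $W$ be the image of a partial isometry $v\in\cP''$ with $v^*v\leq q$ and $vv^*=q'$. It has the required coefficients.

If $g=\sum_i g_i\otimes e_{J_i}\in\cP$ with disjoint intervals $J_i$, then
\[
(g\#y)e_t(g\#y)^*=\sum_i g_i\,ye_{J_i\cap[0,t]}y^*g_i^*\in L^1(P_t).
\]
Adaptedness passes to $L^2$-limits, so $W$ is adapted.
\end{proof}

A free Poisson element of rate $\lambda$ is one whose free cumulants all equal $\lambda$. It is bounded, and it is diffuse when $\lambda\geq1$. The next proof is a free version of Watanabe's characterization of the Poisson process \cite{Wat64}; compare the free L\'evy theorem of \cite{BCG03}.

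\begin{thm}\label{thm:poisson}
Let $y$ be adapted and unpredictable on $q$. Suppose that $p\in P_{t_0}$ and $f\in A(1-e_{t_0})$ are non-zero projections with $p\otimes f\precsim q$ in $\cP''$. Then $pMp$ contains a free Poisson element of rate $\tau(f)/\tau(p)$ which is free from $pP_{t_0}p$.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:normalize} to $q'=p\otimes f$, and divide $W$ by $\tau(p)^{1/2}$. Testing against $1\otimes e_t$ gives $E_A(W^*W)=f$. Testing against $(1-p)\otimes(1-e_{t_0})$ then gives $W=pWf$. Put
\[
\varphi=\frac{\tau}{\tau(p)},\qquad R_t=pP_{\max(t,t_0)}p,\qquad \nu(I)=\frac{\tau(fe_I)}{\tau(p)},\qquad \Pi_t=We_tW^*\in L^1(R_t).
\]
Then
\begin{equation}\label{eq:comp}
\varphi(b\,We_{(s,t]}W^*)=\varphi(b)\,\nu((s,t])\qquad(b\in R_s).
\end{equation}
We will show that $\Pi_1$ is the required element.

\emph{Step 1: integrability.} For $n$ a power of two, let $t_i=i/n$ and $w_i=We_{I_i}$. Let $v_i$ be obtained from the polar decomposition of $w_i$ by replacing $|w_i|$ with $\min(|w_i|,1)$. Then $v_iv_i^*=\min(w_iw_i^*,1)\in R_{t_i}$. Since $\sum_iw_i^*w_i=E_n(W^*W)\to f$ in $L^1$,
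\begin{equation}\label{eq:trunc}
\sum_i\|w_i-v_i\|_2^2\leq\tau\big((E_n(W^*W)-1)_+\big)\to0 .
\end{equation}
Hence $\Pi^n_t:=\sum_{t_i\leq t}v_iv_i^*$ converges to $\Pi_t$ in $L^1$, uniformly in $t$. The Golden--Thompson inequality \cite{Rus72}, the bound $\exp x\leq1+2x$ on $[0,1]$, and \eqref{eq:comp} give, in $pMp$,
\[
\varphi(\exp\Pi^n_{t_i})\leq\varphi\big(\exp(\Pi^n_{t_{i-1}})(p+2w_iw_i^*)\big)=(1+2\nu(I_i))\,\varphi(\exp\Pi^n_{t_{i-1}}).
\]
So the $\Pi^n_t$ are uniformly bounded in $L^r$ for each $r<\infty$. By interpolation, $\Pi^n_t\to\Pi_t$ uniformly in every such $L^r$, and $t\mapsto\Pi_t$ is $L^r$-continuous.

\emph{Step 2: one column sees only the trace.} Let $c$ be a polynomial in one variable with coefficients in $R_0$. We claim that
\begin{equation}\label{eq:T}
T_n(c):=\sum_iv_i^*\,c(\Pi^n_{t_{i-1}})\,v_i\ \longrightarrow\ \big[s\mapsto f(s)\varphi(c(\Pi_s))\big]\in A
\end{equation}
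in every $L^r$ with $r<\infty$. For positive $a_i\in R_{t_{i-1}}$, Jensen's trace inequality for the contractions $v_i$ and \eqref{eq:comp} give
\[
\tau\Big(\big(\textstyle\sum_iv_i^*a_iv_i\big)^r\Big)=\sum_i\tau\big((v_i^*a_iv_i)^r\big)\leq\sum_i\tau(a_i^rw_iw_i^*)\leq\max_i\varphi(a_i^r).
\]
Thus $\|\sum_iv_i^*a_iv_i\|_r\leq4\max_i\|a_i\|_{L^r(\varphi)}$ for arbitrary $a_i\in R_{t_{i-1}}$. So $T_n(c)$ is bounded in each $L^r$, and it suffices to prove convergence in $L^1$.

By the same estimate with $r=1$ and Step 1, we may replace $c(\Pi^n_{t_{i-1}})$ by the value $g_i$ on $I_i$ of a fixed bounded dyadic step function $g$, predictable for $(R_t)$, which is uniformly $L^1$-close to $s\mapsto c(\Pi_s)$. By \eqref{eq:trunc} we may then replace $v_i$ by $w_i$. Finally,
\[
\sum_iw_i^*g_iw_i=E_n(W^*(g\#W))\to E_A(W^*(g\#W)),
\]
and by \eqref{eq:comp} the limit is $s\mapsto f(s)\varphi(g(s))$. This proves \eqref{eq:T}.

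\emph{Step 3: moments.} Let $b_1,\ldots,b_k\in R_0$, and consider the word $b_1xb_2x\cdots b_kx$, read cyclically. Deleting a non-empty set $S$ of occurrences of $x$ leaves words $c^S_1,\ldots,c^S_{|S|}$, each of degree less than $k$. Telescope over $i$, and expand $\Pi^n_{t_i}=\Pi^n_{t_{i-1}}+v_iv_i^*$. For dyadic $t$ and large $n$ this gives
\[
\varphi(b_1\Pi^n_t\cdots b_k\Pi^n_t)=\frac1{\tau(p)}\sum_{S\neq\emptyset}\tau\big(e_tT_n(c^S_1)\cdots T_n(c^S_{|S|})\big).
\]
By \eqref{eq:T} and continuity in $t$,
\begin{equation}\label{eq:moments}
\varphi(b_1\Pi_t\cdots b_k\Pi_t)=\sum_{S\neq\emptyset}\int_0^t\prod_l\varphi\big(c^S_l(\Pi_s)\big)\,d\nu(s)\qquad(0\leq t\leq 1).
\end{equation}

Now let $Z_\lambda$ be a free Poisson element of rate $\lambda$, free from $R_0$. In the moment--cumulant expansion of $\varphi(b_1Z_\lambda\cdots b_kZ_\lambda)$, each block of $Z_\lambda$'s contributes a factor $\lambda$. Differentiation in $\lambda$ marks one such block $S$, and the other blocks sum to $\prod_l\varphi(c_l^S(Z_\lambda))$. So $Z_{\nu([0,t])}$ also satisfies \eqref{eq:moments}. By induction on $k$, the elements $\Pi_t$ and $Z_{\nu([0,t])}$ have the same joint moments with $R_0$. In particular $\Pi_1$ is bounded, has the stated law, and is free from $R_0$.
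\end{proof}

\section{Straightening a Derivation.}\label{sec:straight}

In this section $M=W^*(B,X)$, with $B$ diffuse and $\sigma(X\colon B)>0$. Choose a non-zero real $\delta\in\Der(B\subset B\ang X)$, denote its closure by $\delta$ as well, and write $\ker\delta=L^2(Q)$.

Let $A$ be a masa of $M$ containing a diffuse abelian subalgebra $A_0\subset B$. The $Q$-bimodule $L^2(Q)^\perp$ embeds into the coarse bimodule, so it has no non-zero $A_0$-central vector. Applying this to $a-E_Q(a)$ for $a\in A$ shows that $A\subset Q$. Our goal is to replace $\delta$ by a derivation which behaves like a free difference quotient.

\begin{prop}\label{prop:straight}
There are a weakly dense $*$-algebra $\cM\supset Q$, a derivation $d\in\Der(Q\subset\cM)$, a non-zero projection $q\in\cA$, and an $L^2$-convergent sequence $y_j\in\cM$, such that
\[
d(y_j)\to q\qquad\text{and}\qquad d(y_j^*)\to0\qquad\text{in }L^2(\mmop).
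\]
\end{prop}

Multiplying $\delta$ on the right by algebraic tensors gives approximate solutions, but gives no control of their conjugate variables. To retain control we use a second variable as a source of noise.

\subsection{Two independent variables.}

\begin{lem}\label{lem:two}
There are self-adjoint $x_1,x_2\in\dom(\delta)\cap M$, orthogonal to $Q$, such that the matrix $[E_\cA(\delta(x_i)\delta(x_j)^*)]_{i,j=1}^2$ is invertible on a subset of $[0,1]^2$ of positive measure.
\end{lem}
\begin{proof}
Suppose not. Then the $\cA$-valued Gram matrix of every finite family in $\delta(\dom(\delta)\cap M)$ has rank at most one almost everywhere. Take a non-zero self-adjoint $x\in\dom(\delta)\cap M$ orthogonal to $Q$, so that $x\in L^2_{ac}$ and $\eta:=\delta(x)\neq0$. Let $u\in A$ be the function $\exp(2\pi it)$, and put
\[
\theta_n=\delta(xu^nx)=xu^n\cdot\eta+\eta\cdot u^nx .
\]
Since $u^n\to0$ weakly, the two summands are asymptotically orthogonal; this is immediate for elementary tensors and follows in general by approximation. The Ces\`aro means of $\|xu^n\cdot\eta\|_2^2$ converge to $\ang{E_A(x^2)\cdot\eta,\eta}$. This is positive, because the support $s$ of $E_A(x^2)$ satisfies $s\cdot\eta=\delta(sx)=\eta$. Hence $\|\theta_n\|_2\not\to0$.

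Let $b\in M$. As $x\in L^2_{ac}$, there is $k\in L^1([0,1]^2)$ with $E_A(xu^nb)(s)=\int k(s,t)u^n(t)\,dt$. This tends to zero in $L^1$ by the Riemann--Lebesgue lemma, and so does $E_A(bu^nx)$. Approximating $\eta\zeta^*$ in $L^1$ by algebraic tensors, we get $\|E_\cA(\theta_n\zeta^*)\|_1\to0$ for every $\zeta\in L^2(\mmop)$.

Put $\gamma_n=E_\cA(\theta_n\theta_n^*)^{1/2}$. The rank assumption says that $\gamma_n\gamma_l=|E_\cA(\theta_n\theta_l^*)|$, so $\ang{\gamma_n,\gamma_l}\to0$ for each fixed $l$. The bounded sequence $(\gamma_n)$ is therefore weakly null in $L^2$. By concavity of the square root, $\|\theta_n\|_1\leq\Tr(\gamma_n)\to0$. But $\theta_n=T_n\eta$ with $\|T_n\|\leq2\|x\|$, so for bounded $\eta'$,
\[
\|\theta_n\|_2^2\leq2\|x\|\big(\|\theta_n\|_1\|\eta'\|+\|\theta_n\|_2\|\eta-\eta'\|_2\big).
\]
Thus $\|\theta_n\|_2\to0$, a contradiction.
\end{proof}

Let $\cM$ be the $*$-algebra generated by $Q$, $X$, $x_1$ and $x_2$. The space $\cD:=\Der(Q\subset\cM)$ contains $\delta$, and is a Hilbert space for
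\[
\|d\|_\cD^2=\|\xi_d\|_2^2+\sum_{x\in X\cup\{x_1,x_2\}}\|d(x)\|_2^2 .
\]
By \eqref{eq:Amodule}, right multiplication by a projection of $\cA$ is a contraction on $\cD$.

\subsection{Random Schur multipliers.}
Let $c_n=\sum_{k,l}\varepsilon_{kl}p_{kl}$, where $\varepsilon_{kl}=\varepsilon_{lk}$ are uniform random signs, independent for $k\leq l$. The point of the next lemma is that no derivative of $b$ appears in its bounds.

\begin{lem}\label{lem:signs}
Let $q\in\cA$ be a projection, let $b\in\cM\otimes\cM^\circ$, and put $\lambda=qE_\cA(bb^*)$. For $\zeta\in L^2(\mmop)$ and $d\in\cD$,
\[
\limsup_n\E\|\zeta qc_nb\|_2^2\leq2\Tr\big(E_\cA(\zeta^*\zeta)\lambda\big),\qquad
\limsup_n\E\|dqc_nb\|_\cD^2\leq2\|\lambda\|\,\|d\|_\cD^2 .
\]
\end{lem}
\begin{proof}
For a real-linear map $\Lambda$ into a Hilbert space, $\E\|\Lambda(c_n)\|^2\leq2\sum_{k,l}\|\Lambda(p_{kl})\|^2$. The first bound follows because $\sum p_{kl}bb^*p_{kl}\to E_\cA(bb^*)$ strongly.

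For the second bound it remains to estimate the conjugate variable. Write $b=\sum_ju_j\otimes v_j$ and $\xi=q\#\xi_d$, and apply \eqref{eq:adjoint} to each derivation $dqp_{kl}$. For any $\zeta'\in L^2(\mmop)$, both partial traces of $\zeta'p_{kl}$ have norm at most $n^{-1/2}\|\zeta'p_{kl}\|_2$. So the squares of the error terms sum to $O(1/n)$. The main terms give
\[
\sum_{k,l}\|b^*\#(e_{I_k}\xi e_{I_l})\|_2^2=\sum_{i,j}\ang{E_n(u_iu_j^*)\,\xi\,E_n(v_j^*v_i),\xi}\longrightarrow\ang{E_\cA(bb^*)\#\xi,\xi}\leq\|\lambda\|\,\|\xi_d\|_2^2 .\qedhere
\]
\end{proof}

\subsection{The iteration.}
A \emph{configuration} is a quadruple $(q,m,d_1,d_2)$ in which $q\in\cA$ is a symmetric projection, $m\in\cA$ is symmetric, and $d_i=d_iq\in\cD$. Its \emph{errors}, for $i=1,2$, are
\[
r_i=q\big(d_i(x_1)+m\,d_i(x_2)\big)-1_{i=1}\,q,\qquad s_i=q\,d_i(x_2)-1_{i=2}\,q .
\]
We will drive the $r_i$ to zero while keeping the $s_i$ small. Put $\rho(\zeta)=\|E_\cA(\zeta^*\zeta)\|^{1/2}\in[0,\infty]$. This satisfies the triangle inequality, and does not increase when $\zeta$ is multiplied on either side by a projection of $\cA$.

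\begin{lem}\label{lem:step}
There are universal constants $C>0$ and $0<\kappa<1$ with the following property. Let $0<\theta\leq\kappa$ and $\omega>0$, and suppose that a configuration satisfies
\[
\Tr(q)\leq\omega^2,\qquad\|r_i\|_2\leq\theta\omega,\qquad\|s_i\|_2\leq\omega,\qquad\rho(s_2)\leq\kappa .
\]
Then there is a configuration $(\tilde q,\tilde m,\tilde d_1,\tilde d_2)$ with $\tilde q\leq q$ and
\begin{gather*}
\|\tilde r_i\|_2\leq\tfrac12\theta\omega,\qquad
\|\tilde s_i\|_2\leq\|s_i\|_2+C\theta^{1/4}\omega,\qquad
\rho(\tilde s_2)\leq\rho(s_2)+\theta^{1/8},\\
\Tr(q-\tilde q)\leq C\theta^{1/6}\omega^2,\qquad
\|\tilde m-m\|\leq\theta^{2/3},\qquad
\|\tilde d_i-d_i\tilde q\|_\cD\leq C\theta^{1/4}\big(\|d_1\|_\cD+\|d_2\|_\cD\big).
\end{gather*}
\end{lem}
\begin{proof}
Here $C$ denotes universal constants which do not depend on $\kappa$. Put $a_i=q\,d_i(x_2)$, so that $\|a_i\|_2\leq2\omega$. Choose $b_i,b_i'\in\cM\otimes\cM^\circ$ within $\theta\omega/8$ of $r_i$ and $a_i$, respectively. By Markov's inequality there is a symmetric projection $q'\leq q$ with $\Tr(q-q')\leq C\theta^{1/6}\omega^2$ and
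\[
q'E_\cA(b_ib_i^*)\leq\theta^{11/6},\qquad q'E_\cA(b_i'b_i'^*)\leq\theta^{-1/6}.
\]
Let $\epsilon=\theta^{2/3}$ and $c=q'c_n$, so that $c^2=q'$. Define
\[
\tilde m=m+\epsilon c,\qquad d_i'=d_i-\epsilon^{-1}d_2\,c\,b_i-\epsilon\,d_1\,c\,b_i' .
\]
We have $q'(d_i(x_1)+\tilde m\,d_i(x_2))=1_{i=1}q'+q'r_i+\epsilon ca_i$, with $a_1=s_1$ and $a_2=q+s_2$. Substituting gives
\begin{equation}\label{eq:newerror}
\begin{aligned}
q'\big(d_i'(x_1)+\tilde m\,d_i'(x_2)\big)-1_{i=1}q'
={}&q'(r_i-b_i)+\epsilon c(a_i-b_i')-cs_2cb_i\\
&-\epsilon^{-1}q'r_2cb_i-\epsilon q'r_1cb_i'-\epsilon^2cs_1cb_i' .
\end{aligned}
\end{equation}
Also put
\[
\Delta_i=q(d_i'-d_i)(x_2)=-\epsilon^{-1}a_2cb_i-\epsilon a_1cb_i'.
\]
By Lemma~\ref{lem:signs} and Markov's inequality, we can choose $n$ and the signs so that all of the following hold for $i=1,2$:
\begin{gather*}
\|s_2cb_i\|_2\leq C\kappa\theta\omega,\qquad
\epsilon^{-1}\|r_2cb_i\|_2+\epsilon\|r_1cb_i'\|_2+\epsilon^2\|s_1cb_i'\|_2\leq C\theta^{5/4}\omega,\\
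\|\Delta_i\|_2\leq C\theta^{1/4}\omega,\qquad
\|d_i'-d_i\|_\cD\leq C\theta^{1/4}\big(\|d_1\|_\cD+\|d_2\|_\cD\big).
\end{gather*}
The first estimate uses $\rho(s_2)\leq\kappa$ and $\|b_i\|_2\leq2\theta\omega$. In the others, right multiplication by $cb_i$ contributes a factor $C\theta^{11/12}$, and right multiplication by $cb_i'$ contributes a factor $C\theta^{-1/12}$. So \eqref{eq:newerror} has norm at most $(\frac14+C\kappa+C\theta^{1/4})\theta\omega$, which is at most $\frac12\theta\omega$ for small $\kappa$.

Finally, choose a symmetric projection $\tilde q\leq q'$ with $\tilde qE_\cA(\Delta_2^*\Delta_2)\leq\theta^{1/4}$ and $\Tr(q'-\tilde q)\leq C\theta^{1/4}\omega^2$. Let $\tilde d_i=d_i'\tilde q$. Then $\tilde r_i$ is the compression of \eqref{eq:newerror} by $\tilde q$, and $\tilde s_i=\tilde q(s_i+\Delta_i)\tilde q$. All the stated bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:straight}]
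We first find an initial configuration, by a form of Popa's local quantization (cf.\ \cite{Pop95}). Since $\delta$ is real, the set on which the matrix of Lemma~\ref{lem:two} is invertible is symmetric. Choose $b_1,b_2\in\cM\otimes\cM^\circ$ close to $\delta(x_1)^*,\delta(x_2)^*$ in $L^2$. Then $\Gamma=[E_\cA(\delta(x_j)b_k)]_{j,k}$ has a bounded inverse on some non-zero symmetric projection $q_*\in\cA$. The derivations
\[
\delta_i=\sum_k\delta\, b_k(\Gamma^{-1})_{ki}\,q_*\in\cD
\]
satisfy $E_\cA(\zeta_{ij})=0$, where $\zeta_{ij}=\delta_i(x_j)-1_{i=j}q_*$.

For any $\zeta\in L^2(\mmop)$, as $n\to\infty$,
\[
\sum_{k,l}\|p_{kl}\zeta p_{kl}\|_2^2\to\|E_\cA(\zeta)\|_2^2,\qquad\sum_{k,l}\|p_{kl}\zeta p_{lk}\|_2^2\to0 .
\]
For the second limit it suffices to consider $\zeta=a\otimes b$, where the sum is at most $\|a\|_2^2\|b\|^2/n$. The projections $q_*(p_{kl}+p_{lk})$ with $k<l$ have total trace tending to $\Tr(q_*)$. So, given $\theta_0>0$, one of them, say $\hat q$, has trace $\omega^2>0$ and satisfies $\|\hat q\zeta_{ij}\hat q\|_2\leq\theta_0\omega$ for all $i,j$. Fix the corresponding $p_{kl}$.

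Remove from $\hat q$ a symmetric projection of trace at most $2\theta_0\omega^2$, to obtain $q_0$ with $\rho(q_0\zeta_{22}q_0)\leq\theta_0^{1/2}$. Starting from $(q_0,0,\delta_1q_0,\delta_2q_0)$, apply Lemma~\ref{lem:step} with $\theta=2^{-j}\theta_0$ for $j=0,1,\ldots$. All increments are summable. For $\theta_0$ small enough the hypotheses therefore persist, and the projections decrease to some $q_\infty$ of trace at least $\omega^2/2$. The multipliers converge in norm to a symmetric $m$.

At each step $\|d_1\|_\cD+\|d_2\|_\cD$ grows by a factor of at most $1+2C\theta^{1/4}$, so it stays bounded. Hence the derivations $d_1q_\infty$ converge in $\cD$ to some $d_\infty$, and
\[
q_\infty\big(d_\infty(x_1)+m\,d_\infty(x_2)\big)=q_\infty .
\]

Let $q=q_\infty p_{kl}$ and $d=d_\infty q$. Then $q\neq0$, $q+q^\dagger=q_\infty$ and $qq^\dagger=0$. Choose bounded sequences $f_j,g_j$ in $A\otimes A^\circ$ converging strongly to $q$ and $qm$, and put
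\[
y_j=f_j\#x_1+g_j\#x_2,\qquad\text{so that}\qquad y_j^*=f_j^\dagger\#x_1+g_j^\dagger\#x_2 .
\]
The sequence $(y_j)$ converges in $L^2$ because $x_1,x_2\in L^2_{ac}$. Moreover $d(y_j)\to q$ and $d(y_j^*)\to q^\dagger q=0$.
\end{proof}

\section{Free Stein Dimension and Freeness.}\label{sec:main}

We will use the following observation. If a Haar unitary $u$ is free from a diffuse algebra $N$, then the algebras $u^jNu^{-j}$, $j\geq0$, are free. So $W^*(N,u)$ contains a copy of $L(\F_\infty)$ free from $N$. This also accounts for the last sentence of Theorem~\ref{thm:A}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume (2), and let $s\in zMz$ be a standard semicircular element free from $Bz$. The derivation on $B\ang{z,s}$ which vanishes on $B$ and $z$ and sends $s$ to $z\otimes z$ has conjugate variable $\tau(z)s$. So $\sigma(z,s\colon B)>0$.

Assume (1). We may suppose that $M=W^*(B,X)$. Take $d$, $q$ and $y_j$ from Proposition~\ref{prop:straight}, and let $y=\lim y_j$.

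\emph{The filtration.} Let $d_t$ be the derivation $x\mapsto d(x)(1\otimes(1-e_t))$. Apply Proposition~\ref{prop:DL} to the direct sum of its real and imaginary parts. This gives a von Neumann algebra $P_t\supset Q$ such that $L^2(P_t)$ consists of the $L^2$-limits of sequences $b_k\in\cM$ with $d_t(b_k)\to0$ and $d_t(b_k^*)\to0$. These algebras increase with $t$. We have
\[
d_t(y_je_t)\to(1\otimes e_t)\,q\,(1\otimes(1-e_t))=0\qquad\text{and}\qquad d_t(e_ty_j^*)\to0.
\]
So $ye_t\in L^2(P_t)$, and $y$ is adapted. Note also that $q\in\cA\subset\cP''$.

\emph{Unpredictability.} Let $I=(s,t]$ and $b\in P_s$, and choose $b_k\to b$ as above. Then
\[
\ang{b_ky_je_I,\xi_d}=\Tr\big((b_k\otimes e_I)d(y_j)\big)+\Tr\big((1\otimes y_j)\,d_s(b_k)(1\otimes e_I)\big).
\]
Let $k\to\infty$ and then $j\to\infty$. By linearity,
\[
\ang{g\#y,\xi_d}=\Tr(gq)\qquad(g\in\cP).
\]
Hence $y$ is unpredictable on $q$.

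\emph{Choice of the corner.} As $A\subset P_t$ is a masa, the center of $P_t$ lies in $A$. If $z_1,z_2$ are orthogonal central projections of $P_t$, then $z_1ye_tz_2=0$, and closability of $d$ gives $(z_1\otimes e_tz_2)q=0$. Refining central partitions of unity, we obtain
\[
q(1\otimes e_t)\leq z_t\otimes1,
\]
where $z_t$ is the sum of the minimal central projections of $P_t$.

Suppose that $q(z_t\otimes(1-e_t))=0$ for every rational $t$. Then for almost every $s$ and every rational $t$, the section $q(s,\cdot)$ vanishes almost everywhere on $[0,t]$ or on $(t,1]$. This forces $q=0$, which is false. So there are $t_0$ and a minimal central projection $z$ of $P_{t_0}$ with $q(z\otimes(1-e_{t_0}))\neq0$.

The algebra $N=P_{t_0}z$ is a $\mathrm{II}_1$ factor, and $N\bar\otimes A(1-e_{t_0})\subset\cP''$. By comparing center-valued traces in this subalgebra, we find a non-zero projection $f\in A(1-e_{t_0})$ such that $p\otimes f\precsim q$ for all sufficiently small projections $p\in N$. Take such a $p$ with $\tau(p)=\tau(z)/k\leq\tau(f)$, where $k$ is an integer.

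By Theorem~\ref{thm:poisson}, $pMp$ contains a diffuse element free from $pNp$. It therefore contains $k^2$ $*$-free circular elements which are free from $pNp$. Identify $N\subset zMz$ with $M_k(pNp)\subset M_k(pMp)$. The matrix formed by these elements is an $N$-valued circular element whose covariance is a multiple of the trace, so it is circular and free from $N$. Its polar part is a Haar unitary. Since $z\in B'\cap M$ and $Bz\subset N$, this proves (2).
\end{proof}

The projection $z$ cannot be omitted, as one sees by embedding $B$ diagonally in $(B*L(\mathbb Z))\oplus B$.

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Under the conditions of Theorem~\ref{thm:A}, a corner of $M$ contains $L(\F_\infty)$ unitally. If $M$ is a factor then so does $M$, since all amplifications of $L(\F_\infty)$ are isomorphic \cite{Rad92}. Conversely, a free semicircular pair has $\sigma(s_2\colon W^*(s_1))=1$. This proves the first assertion.

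(1) The algebra $W^*(x_1)$ is diffuse \cite{Voi98}. The free difference quotient $\partial_n$ vanishes on $x_1$ and has a conjugate variable, so $\sigma(x_2,\ldots,x_n\colon W^*(x_1))>0$.

(2) Let $\mathcal UG$ be the algebra of operators affiliated with $L(G)$. For every subgroup $K\leq G$, the $L(G)$-dimension of $H^1(K,\mathcal UG)$ is $\beta_1^{(2)}(K)$ \cite{PT11}. So restriction from $G$ to $H$ is not injective, and there is a non-zero cocycle $c\colon G\to\mathcal UG$ vanishing on $H$. After multiplying on the right by a projection of trace close to one, we may assume that $c$ takes values in $\ell^2G$.

Pick $g_0$ with $c(g_0)\neq0$, and let $K=\ang{H,g_0}$. Since $\ell^2G$ is a multiple of $\ell^2K$, there is a non-zero cocycle $c\colon K\to\ell^2K$ vanishing on $H$. Then
\[
d(u_g)=\sum_{k\in K}c(g)(k)\,u_k\otimes u_{k^{-1}g}
\]
is a non-zero derivation on $\C[K]$ which vanishes on $\C[H]$. Its conjugate variable is $0$, because $\Tr(d(u_g))=c(g)(1)\tau(u_g)=0$. Thus $\sigma(u_{g_0},u_{g_0}^*\colon L(H))>0$, and $L(H)$ is diffuse.

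(3) Suppose that $\beta_1^{(2)}(G)\geq1$. Then $G$ is not locally finite. Adding generators one at a time, we find an infinite subgroup $H=\ang{F,g}$ with $F$ a finite subgroup. A cocycle on $H$ is determined by its restriction to $F$ and its value at $g$, so $\beta_1^{(2)}(H)\leq1-1/|F|<1$, and (2) applies. If $G$ is residually finite with $\beta_1^{(2)}(G)>0$, then a subgroup of sufficiently large finite index has $\beta_1^{(2)}\geq1$.
\end{proof}

\section{Weak Free Complementation.}\label{sec:wfc}

An arbitrary amenable subalgebra of a free group factor does not come with a derivation vanishing on it. We obtain unpredictability from entropy instead. As in Hayes' approach to the Peterson--Thom conjecture \cite{Hay22}, the starting point is that the subalgebra has few microstates up to conjugation.

\subsection{The matrix model.}
Write $M=L(\F_\infty)=A*W^*(c_1,c_2,\ldots)$, where $A=L^\infty[0,1]$ and the $c_j$ are $*$-free circular elements. Then $A$ is a masa. In $M_N(\C)$, let $e_t$ be the projection onto the first $\lfloor tN\rfloor$ coordinates. Let $G,G_1,G_2,\ldots$ be independent Ginibre matrices, with $\E\|G\|_2^2=1$ for the normalized trace $\tr$. By asymptotic freeness \cite{VDN92}, the $e_t$ and $G_j$ converge in $*$-moments, in probability, to the $e_t$ and $c_j$.

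The condition $h(B\colon M)<\infty$ provides a constant $K$ with the following property \cite{Hay18}. Given a finite tuple in $B$ and $r>0$, its $N\times N$ microstates which extend to sufficiently good microstates of $M$ are covered, for large $N$, by the $r$-neighborhoods in $\|\cdot\|_2$ of $\exp(KN^2)$ unitary orbits. For amenable $B$ one orbit suffices.

Let $b=(b_l)$ be a generating sequence for $B$. By Kaplansky density, there are bounded random matrices, depending only on $(G_j)$, which converge to $b$ jointly with the above model. Apply the covering to longer and longer initial segments, with $r\to0$ slowly as $N\to\infty$. We obtain a random unitary $U$ and a random sequence of matrices $\beta=(\beta_l)$, both depending only on $(G_j)$, such that:
\begin{itemize}
\item $\beta$ takes at most $\exp(KN^2)$ values, and each $\|\beta_l\|$ is bounded independently of $N$;
\item $(U^*\beta U,(e_t),(G_j))$ converges in $*$-moments, in probability, to $(b,(e_t),(c_j))$.
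\end{itemize}

For a random matrix $Z$, let $\Ent(Z)$ be its differential entropy minus that of $G$, divided by $N^2$. Let $W_2$ be the classical Wasserstein distance for $\|\cdot\|_2$, and let $I$ denote mutual information. We use three standard facts.
\begin{enumerate}
\item[(E1)] $\Ent(Z)\leq\log\E\|Z\|_2^2$.
\item[(E2)] If $G$ is independent of $Z$ and $Z'$, then $|\Ent(Z+\epsilon G)-\Ent(Z'+\epsilon G)|\leq2\epsilon^{-1}W_2(Z,Z')$. This is the HWI inequality \cite{OV00} for Lebesgue measure, together with the fact that convolution decreases Fisher information.
\item[(E3)] For any random variable $F$, there is a Ginibre matrix $\tilde G$ on an extension of the probability space, independent of $F$, with $\E\|G_j-\tilde G\|_2^2\leq N^{-2}I(G_j;F)$. This is Talagrand's inequality \cite{Tal96}, applied conditionally on $F$.
\end{enumerate}
All limits in $N$ below are taken along a fixed free ultrafilter.

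\begin{lem}\label{lem:entropy}
There are $j_1<j_2<\cdots$ such that the matrices
\[
Z_k=\sum_{i=1}^k2^{-i/2}UG_{j_i}+2^{-k/2}G
\]
satisfy $\lim_N\Ent(Z_k)\geq-2$ for every $k$.
\end{lem}
\begin{proof}
We first claim that for every $l\geq0$ and $\eta>0$ there is $j>l$ with
\begin{equation}\label{eq:fresh}
\lim_NW_2\big((UG_1,\ldots,UG_l,UG_j),\,(UG_1,\ldots,UG_l,G)\big)\leq\eta .
\end{equation}
Let $\hat U$ be a point nearest to $U$ in an operator norm $r$-net of the unitary group having at most $\exp(C_rN^2)$ elements. Put $F=(\hat U,G_1,\ldots,G_l)$. Since the $G_j$ are independent,
\[
\sum_{j=l+1}^{l+m}I(G_j;F)\leq I(G_{l+1},\ldots,G_{l+m};F)\leq C_rN^2 .
\]
Along the ultrafilter, some fixed $j$ in this range has $I(G_j;F)\leq C_rN^2/m$. Take $\tilde G$ from (E3). Then $\hat U\tilde G$ is a Ginibre matrix independent of $F$. So the distance in \eqref{eq:fresh}, with $\hat U$ in place of $U$, is at most $\sqrt{C_r/m}$. Restoring $U$ costs at most $2r\sqrt{l+1}$. Choosing $r$ small and then $m$ large proves the claim.

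We have $\Ent(Z_0)=0$. If $UG_{j_{k+1}}$ is replaced in $Z_{k+1}$ by an independent Ginibre matrix, the result has the law of $Z_k$. By \eqref{eq:fresh} and (E2), we can therefore choose $j_{k+1}$ so that $\lim_N\Ent(Z_{k+1})\geq\lim_N\Ent(Z_k)-2^{-k}$.
\end{proof}

\subsection{The free element.}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Since $L(\F_n)\cong L(\F_\infty)$ \cite{OAI26,Shl26}, we may work in the setting above. Put
\[
y=\sum_{i\geq1}2^{-i/2}c_{j_i},\qquad P_t=W^*\big(B,\ ye_sy^*\colon s\leq t\big).
\]
Then $y$ is adapted. We will show that it is unpredictable on $1$. Theorem~\ref{thm:poisson}, with $t_0=0$ and $p=f=1$, then gives a diffuse element free from $B$.

Suppose not. Then there is $\gamma>0$ such that for every $L>0$ some positive contraction
\[
g=\sum_ig_i\otimes e_{J_i}\in\cP,\qquad J_i=(t_{i-1},t_i],
\]
where the $J_i$ partition $(0,1]$, satisfies $\Tr(g)>\gamma$ and $\|g\#y\|_2<1/L$. By Kaplansky density we may assume that $g_i=F_i(b,y)$, where $F_i(b,y)$ is the truncation to $[0,1]$ of a self-adjoint $*$-polynomial in the $b_l$ and in finitely many $ye_sy^*$ with $s\leq t_{i-1}$.

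Let $c$ be a circular element free from $M$, and put $y_k=\sum_{i\leq k}2^{-i/2}c_{j_i}+2^{-k/2}c$. Since $y_k\to y$ in norm, both strict inequalities remain true when $y$ is replaced throughout by $y_k$, for some large $k$. The matrix $U^*G$ is Ginibre and independent of $(G_j)$, so $(U^*\beta U,(e_t),U^*Z_k)$ converges to $(b,(e_t),y_k)$. Also
\[
F_i(\beta,Z_k)=UF_i(U^*\beta U,U^*Z_k)U^*.
\]
Hence the random matrix
\[
\Psi=\sum_i\big(1+LF_i(\beta,Z_k)\big)Z_ke_{J_i}
\]
satisfies $\lim_N\E\|\Psi\|_2^2\leq4$.

Given $\beta$, the matrix $F_i(\beta,Z_k)$ depends only on the blocks of columns preceding $Z_ke_{J_i}$. So $Z_k\mapsto\Psi$ is a block triangular bijection, linear in each diagonal block. The chain rule for entropy gives
\[
\Ent(\Psi)\geq\Ent(\Psi\mid\beta)=\Ent(Z_k\mid\beta)+2\sum_i\tr(e_{J_i})\,\E\tr\log\big(1+LF_i(\beta,Z_k)\big).
\]
We have $\Ent(Z_k\mid\beta)\geq\Ent(Z_k)-K$, and $\log(1+Lx)\geq x\log(1+L)$ for $0\leq x\leq1$. By (E1) and Lemma~\ref{lem:entropy},
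\[
\log4\geq-2-K+2\gamma\log(1+L).
\]
This is false for large $L$.
\end{proof}

\begin{rem}
Two questions are left open by these arguments.
\begin{enumerate}
\item Does $\sigma(X)>1$ imply that $W^*(X)$ contains $L(\F_2)$? Section~\ref{sec:straight} needs a derivation which vanishes exactly on a diffuse subalgebra, and we do not know how to obtain one from $\sigma(X)>1$ alone. Corollary~\ref{cor:B} likewise does not cover every group with $\beta_1^{(2)}>0$. Any group it misses has $\beta_1^{(2)}<1$, is not residually finite, and has no infinite amenable subgroup.
\item Can the free subalgebra in Theorem~\ref{thm:A} or Theorem~\ref{thm:C} be chosen to be a free product factor of the algebra it lies in? The normalization in Lemma~\ref{lem:normalize} may lose information about $y$. We therefore make no claim about generation, or about Popa's full free complementation problem.
\end{enumerate}
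\end{rem}

\end{document}
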